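\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gro}{\mathbf{K}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\bt}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\stb}{sb}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{qA}{Question A}
\newtheorem*{qB}{Question B}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
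\newtheorem{exam}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}
\title[Birational types at infinity]{Birational types at infinity with applications to the cancellation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field of characteristic zero. We show that $K$ is determined up to isomorphism by the field $K(x)$ together with any one non-constant polynomial in $x$. It follows that varieties $X$ and $Y$ with $X\times\A^1\cong Y\times\A^1$ are birational, which answers the one-variable case of a question of Abhyankar, Eakin and Heinzer for such varieties. It also follows that a smooth affine variety has the cancellation property, in any number of variables, unless its class in the Grothendieck ring is divisible by the class of the affine line.
\end{abstract}

\maketitle

\section{Introduction}

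Fix a field $k$ of characteristic zero. The cancellation problem asks how much of a $k$-variety $X$ can be recovered from $X\times\A^m$. The examples of Hochster \cite{Ho} and Danielewski \cite{Da} show that the isomorphism class of $X$ can be lost already for $m=1$. The analogous problem for function fields, due to Zariski, has a negative answer as well: since there are stably rational varieties that are not rational \cite{BCSS}, a field $K$ is not determined by $K(x)$. This paper concerns the ground between these two negative results.

\subsection{The birational type at infinity of a polynomial}
Let $F$ be a function field of transcendence degree $n\geq 1$ over $k$, and let $A\subset F$ be a finitely generated $k$-algebra. On a sufficiently high smooth projective model of $F$, the poles of the elements of $A$ form a strict normal crossings divisor. We set
$$\partial(F,A)=\sum_S(-1)^{c(S)-1}\bt{S\times\PP^{c(S)-1}},$$
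where $S$ runs over the strata of this divisor and $c(S)$ is the codimension of $S$ in the model. The sum lies in the free abelian group on birational types of dimension $n-1$. It is an instance of the boundary map of Kontsevich and Tschinkel \cite{KT}, which refines a construction of Nicaise and Shinder \cite{NS}. We call it the \emph{birational type at infinity} of $A$. Our main result (Theorem~\ref{thm:main}) computes it for algebras of polynomials.

\begin{thm*}
Let $K$ be a function field over $k$, and let $A$ be a finitely generated $k$-subalgebra of $K[x]$ that is not contained in $K$. Then
$$\partial(K(x),A)=\bt{K}.$$
\end{thm*}

\noindent The point is that the left hand side makes no reference to $K$ or $x$. Nothing is assumed about the degrees of the polynomials, or about the zeros and poles of their coefficients and discriminants.

For the proof we write $\partial(K(x),A)$ as an Euler integral over a cone complex of valuations on $K(x)$, and we integrate first over the valuations with a given restriction to $K$. These form a tree rooted at $x=\infty$. Each vertex has the same residue field as the points of the edge leading from it towards the root, and their contributions cancel. We take the Fubini formula for the bounded Euler characteristic, and the device of discarding half-open segments, from Nicaise and Payne \cite{NP}.

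\subsection{Applications}
We apply the theorem to two questions on cancellation. The first goes back to \cite{AEH}.

\begin{qA}[Abhyankar--Eakin--Heinzer, 1972]
Let $R$ and $R'$ be domains such that $R[x_1,\ldots,x_m]\cong R'[y_1,\ldots,y_m]$. Are the fraction fields of $R$ and $R'$ isomorphic?
\end{qA}

The answer is yes for complex varieties of dimension at most two, where stably birational varieties of equal dimension are birational. That argument breaks down in higher dimensions, by \cite{BCSS}. We give a positive answer for $m=1$ in every dimension, for all $k$-algebras with finitely generated fraction fields (Corollary~\ref{cor:AEH}). In fact we prove more: if $K(x)=L(y)$, and a single element of this field is a non-constant polynomial both in $x$ and in $y$, then $K\cong L$ (Theorem~\ref{thm:fields}). In particular, all the $\A^1$-cylinders in an affine variety have birational bases.

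The second question concerns arbitrary $m$. An affine variety $X$ has the \emph{strong cancellation property} if, for every $m$, every isomorphism $X\times\A^m\to Y\times\A^m$ lies over an isomorphism $X\to Y$.

\begin{qB}
Which affine varieties have the strong cancellation property?
\end{qB}

Iitaka and Fujita \cite{IF} proved it for varieties of non-negative logarithmic Kodaira dimension, and it holds more generally when $X$ is not covered by images of $\A^1$ \cite{Dr}. If $X$ has no non-trivial action of the additive group, then the conclusion holds for $m=1$ \cite{CM}, but Dubouloz showed that it can fail for $m=2$ \cite{Du}. Thus, for $m\geq 2$, these criteria say nothing about varieties covered by affine lines.

We prove that a smooth affine variety has the strong cancellation property whenever its class in the Grothendieck ring is not divisible by $\LL=[\A^1]$. There is a similar criterion in the singular case; see Theorem~\ref{thm:strong}. It applies to the complement of every smooth stably irrational hypersurface in projective space. For Fano hypersurfaces these complements are rational and covered by affine lines. We also obtain new cases of the stable equivalence problem for affine hypersurfaces (Corollary~\ref{cor:stableq}).

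Two earlier papers are close to ours. Dubouloz and Kishimoto \cite{DK} used irrationality to construct affine threefolds that are covered by affine lines but contain no cylinder. Hu and Wu \cite{HW} proved Carrell's rationality conjecture by applying the invariant $\beta_d$ of Section~\ref{ss:graded} to the orbit stratification of a projective variety with an additive group action. In our setting no group needs to preserve $A$, and this is essential for Question B.

We do not settle Question A for $m\geq 2$, and we do not treat positive characteristic.

\subsection{Plan of the paper}
Section~\ref{sec:type} defines the birational type at infinity and expresses it as an integral over a skeleton (Proposition~\ref{prop:integral}). Section~\ref{sec:main} contains the proof of the main theorem, in two steps: we construct a map between skeleta, and then we integrate over its fibers. Section~\ref{sec:appli} deals with Questions A and B. Section~\ref{sec:several} shows that the result on fields does not extend to several variables.

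\subsection{Notation}
A \emph{variety} is an integral separated $k$-scheme of finite type, and a \emph{function field} is a finitely generated extension of $k$. Morphisms and products are taken over $k$. A \emph{model} of a function field $F$ is a smooth projective variety with function field $F$. A \emph{cylinder} in a variety is an open subvariety of the form $Z\times\A^1$, and $Z$ is its \emph{base}.

We write $\Bir_d$ for the set of isomorphism classes of function fields of transcendence degree $d$, and $\bt{F}$ or $\bt{X}$ for the class of a field or a variety. The set of stable birational classes of varieties is denoted by $\SB$. Valuations are trivial on $k$ and take values in $\Q$. The residue field of a point or a valuation $w$ is denoted by $\kappa(w)$. We abbreviate ``strict normal crossings'' to ``snc''.

\section{Birational types at infinity}\label{sec:type}

\subsection{Grothendieck groups in bounded dimension}\label{ss:graded}
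Let $\gro_{\leq d}$ be the abelian group generated by the $k$-schemes of finite type of dimension at most $d$, subject to the scissor relations among such schemes. Nicaise and Ottem, refining a theorem of Bittner \cite{Bi}, showed that $\gro_{\leq d}$ is presented by the smooth proper varieties of dimension at most $d$ and their blow-up relations \cite[Theorem 2.4.2]{NO}. Hence there is a unique homomorphism
$$\beta_d:\gro_{\leq d}\to\Z[\Bir_d]$$
such that $\beta_d[W]=\bt{W\times\PP^{d-e}}$ for every smooth proper variety $W$ of dimension $e\leq d$; see \cite[Remark 2.5.4]{NO}. It satisfies
\begin{equation}\label{eq:kill}
\beta_d[S\times\A^1]=0\qquad\text{if }\dim S\leq d-1.
\end{equation}
Indeed, by additivity we may take $S$ smooth and proper, and then $[S\times\A^1]=[S\times\PP^1]-[S]$.

The stable version of $\beta_d$ is the homomorphism $\stb:\gro(\Var_k)\to\Z[\SB]$ on the Grothendieck ring of varieties, which sends a smooth proper variety to its stable birational class. Its kernel is the ideal generated by $\LL$ \cite{LL,Bi}. The image of $\beta_d[S]$ in $\Z[\SB]$ is $\stb[S]$.

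\begin{lemma}\label{lemm:invariance}
Let $h:W'\to W$ be a birational morphism of smooth projective varieties of dimension $n\geq 1$, and let $Y\subsetneq W$ be a closed subset. Then $\beta_{n-1}[h^{-1}(Y)]=\beta_{n-1}[Y]$.
\end{lemma}
\begin{proof}
By weak factorization \cite{AKMW,AT}, the map $h$ is a composition of blow-ups and blow-downs with smooth centers, between smooth projective varieties that all map to $W$. So we may assume that $h$ is the blow-up of a smooth subvariety $C$ of codimension $c$. In that case
$$[h^{-1}(Y)]=[Y]+\sum_{j=1}^{c-1}[(Y\cap C)\times\A^j]$$
in $\gro_{\leq n-1}$, and we apply \eqref{eq:kill}.
\end{proof}

\subsection{The divisor at infinity}\label{ss:def}
Let $F$ be a function field of transcendence degree $n\geq1$, and let $A=k[f_1,\ldots,f_r]$ be a subalgebra of $F$. We call a model $W$ of $F$ \emph{adapted} if
$$(1:f_1:\cdots:f_r):W\dashrightarrow\PP^r$$
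is a morphism. Adapted models exist by resolution of singularities. The pullback $D$ of the hyperplane at infinity is then an effective divisor on $W$, possibly zero, which we call the \emph{divisor at infinity}. Its support consists of the points $\xi$ such that $A\not\subset\cO_{W,\xi}$.

\begin{definition}
The \emph{birational type at infinity} of $A$ in $F$ is
$$\partial(F,A)=\beta_{n-1}[\Supp D]\ \in\Z[\Bir_{n-1}].$$
For an affine variety $X$ of positive dimension, we set $\partial X=\partial(k(X),\cO(X))$.
\end{definition}

This depends neither on the generators nor on the model. Given two choices, take a model that dominates both. The two supports have the same preimage there, namely the set of points $\xi$ with $A\not\subset\cO_\xi$, so Lemma~\ref{lemm:invariance} applies. If $\Supp D$ is an snc divisor, inclusion-exclusion gives
\begin{equation}\label{eq:snc}
\partial(F,A)=\sum_S(-1)^{c(S)-1}\bt{S\times\PP^{c(S)-1}}.
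\end{equation}
Here $S$ runs over the irreducible components of the intersections of one or more components of $D$, and $c(S)$ is the codimension of $S$ in $W$.

\begin{exam}\label{exam:smooth}
Let $X$ be a smooth affine variety of dimension $n\geq 1$, with a smooth projective compactification $\overline X$. Then
$$\partial X=\beta_{n-1}[\overline X\setminus X].$$
To see this, choose an adapted model $h:W\to\overline X$. Then $h^{-1}(X)$ is a dense open subset of $W\setminus\Supp D$, and both are proper over $X$. So they are equal, and we conclude by Lemma~\ref{lemm:invariance}.
\end{exam}

\subsection{The bounded Euler characteristic}
A subset of $\Q^m$ is \emph{constructible} if it lies in the Boolean algebra generated by the closed rational half-spaces. The \emph{bounded Euler characteristic} $\chi'$ is the additive function on constructible sets that equals $1$ on all non-empty closed convex polyhedra. It is $1$ on a closed half-line, and $0$ on an open half-line and on a half-open segment.

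A function $\varphi$ from $\Q^m$ to an abelian group is \emph{constructible} if it has finitely many values and constructible level sets. Its integral is $\int\varphi\,d\chi'=\sum_a\chi'(\varphi^{-1}(a))\,a$. If $\rho:\Q^m\to\Q^{l}$ is linear, then the integral of $\varphi$ over $\rho^{-1}(v)$ is a constructible function of $v$, and
\begin{equation}\label{eq:fubini}
\int_{\Q^m}\varphi\,d\chi'=\int_{v\in\Q^l}\Big(\int_{\rho^{-1}(v)}\varphi\,d\chi'\Big)\,d\chi';
\end{equation}
see \cite[\S3.1]{NP}. In particular, $\chi'(\Q_{>0}^J)=0$ for every non-empty finite set $J$.

\begin{lemma}\label{lemm:orthant}
Let $J$ be a non-empty finite set, and let $m_j$, $j\in J$, be non-negative integers. The bounded Euler characteristic of
$$\Big\{a\in\Q_{>0}^J\ \Big|\ \sum m_ja_j\geq1\Big\}$$
is $(-1)^{|J|-1}$ if all the $m_j$ are positive, and $0$ otherwise.
\end{lemma}
\begin{proof}
Set $J_0=\{j\mid m_j=0\}$. For $J'\subset J$, the closed polyhedron $\{a\in\Q_{\geq0}^{J'}\mid\sum m_ja_j\geq1\}$ is empty exactly when $J'\subset J_0$. By inclusion-exclusion, the number we want is
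$$\sum_{J'\subset J}(-1)^{|J\setminus J'|}-\sum_{J'\subset J_0}(-1)^{|J\setminus J'|}.$$
The first sum vanishes. The second is $(-1)^{|J|}$ if $J_0$ is empty, and vanishes otherwise.
\end{proof}

\subsection{Integration over skeleta}\label{ss:skeleta}
Let $W$ be a model of $F$, and let $\Delta=\sum_{i\in I}\Delta_i$ be an snc divisor on $W$. A \emph{stratum} is an irreducible component $S$ of $\bigcap_{j\in J}\Delta_j$ for some $J\subset I$. We write $J=J(S)$, and we allow $J=\emptyset$ and $S=W$. For $a\in\Q_{>0}^{J(S)}$, let $w_{S,a}$ be the monomial valuation centered at the generic point of $S$ that gives the value $a_j$ to a local equation of $\Delta_j$. These valuations form an open cone $\sigma_S\cong\Q_{>0}^{J(S)}$, and $\sigma_W$ consists of the trivial valuation. The \emph{skeleton} of $(W,\Delta)$ is
$$\Sk(W,\Delta)=\bigsqcup_S\sigma_S.$$
We use the following standard facts; see for instance \cite[\S\S3--5]{JM}.
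\begin{enumerate}
\item[(a)] If $S\neq W$, then $w_{S,a}$ is divisorial, and its residue field is purely transcendental of degree $|J(S)|-1$ over $k(S)$.
\item[(b)] Every divisorial valuation has non-negative log discrepancy with respect to $(W,\Delta)$. The log discrepancy is zero if and only if the valuation lies in $\Sk(W,\Delta)$.
\item[(c)] If we blow up $\Delta_i\cap\Delta_j$ and replace $\Delta$ by its reduced preimage, then the skeleton is unchanged as a set of valuations, and its cones are subdivided linearly.
\end{enumerate}
We call the operation in (c) an \emph{elementary blow-up}. Constructible functions on the skeleton and their integrals are defined cone by cone. The integrals are not affected by elementary blow-ups.

For a non-trivial $w\in\Sk(W,\Delta)$, set
$$b(w)=\bt{\kappa(w)}\in\Z[\Bir_{n-1}],\qquad \mu(w)=\max\{0,-w(f_1),\ldots,-w(f_r)\}.$$
Let both functions vanish at the trivial valuation.

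\begin{prop}\label{prop:integral}
Suppose that $W$ is adapted and that $\Supp D\subset\Delta$. Then
$$\partial(F,A)=\int_{\Sk(W,\Delta)\cap\{\mu\geq1\}}b\;d\chi'.$$
\end{prop}
\begin{proof}
Write $D=\sum m_i\Delta_i$. If $g$ is a local equation for $D$, then $g,gf_1,\ldots,gf_r$ are regular and generate the unit ideal. Therefore
\begin{equation}\label{eq:mu}
\mu(w_{S,a})=w_{S,a}(g)=\sum_{j\in J(S)}m_ja_j.
\end{equation}
For $S\neq W$, the function $b$ is constant on $\sigma_S$ with value $\bt{S\times\PP^{|J(S)|-1}}$, by (a). Lemma~\ref{lemm:orthant} now identifies the integral with the right hand side of \eqref{eq:snc}.
\end{proof}

\section{The birational type at infinity of a polynomial}\label{sec:main}

\subsection{Models of the projective line}
The geometric input for the main theorem is a lemma on arithmetic surfaces. Its first part is a form of the ruled residue theorem of Nagata and Ohm \cite{Na,Oh} that also identifies the base of the ruling.

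Let $\Lambda$ be a discrete valuation ring containing $k$, with fraction field $K$ and residue field $\kappa$. Let $\cW$ be a regular flat projective $\Lambda$-scheme with generic fiber $\PP^1_K$ and special fiber $\cW_\kappa=\sum_CN_CC$. Let $H$ be the closure of the point $\infty\in\PP^1(K)$, and assume that $H+\sum C$ is an snc divisor. The section $H$ meets a unique component $C_0$, in a $\kappa$-rational point $p_{C_0}$. Let $G$ be the graph with one vertex for each component $C$, and one edge for each point where two components meet.

\begin{lemma}\label{lemm:tree}
The graph $G$ is a tree. For $C\neq C_0$, let $C^+$ be the neighbor of $C$ on the path to $C_0$, and let $p_C$ be the point $C\cap C^+$. Then the following hold.
\begin{enumerate}
\item Every component $C$ is isomorphic to the projective line over $\kappa(p_C)$.
\item If a divisor $D=dH+\sum_Cm_CC$ has non-negative degree on all the components of $\cW_\kappa$, then $m_C/N_C\leq m_{C^+}/N_{C^+}$ for every $C\neq C_0$.
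\end{enumerate}
\end{lemma}
\begin{proof}
The regular surfaces $\cW$ and $\PP^1_\Lambda$ are related by blow-ups and blow-downs of closed points, so $H^1(\cW,\cO_{\cW})=0$. Coherent sheaves on $\cW$ have no $H^2$, because the fibers are curves. Hence the reduced special fiber $Y$ satisfies $H^1(Y,\cO_Y)=0$. Moreover, $H^0(Y,\cO_Y)=\kappa$, since $Y$ is reduced and connected and has a rational point. Consider the exact sequence
$$0\to\cO_Y\to\bigoplus_C\cO_C\to\bigoplus_p\kappa(p)\to0,$$
where $p$ runs over the edges of $G$, and set $\kappa_C=H^0(C,\cO_C)$. Note that $\kappa_{C_0}=\kappa$. Taking cohomology, we find that $H^1(C,\cO_C)=0$ for all $C$, and that
\begin{equation}\label{eq:count}
\sum_{C\neq C_0}[\kappa_C:\kappa]=\sum_p[\kappa(p):\kappa].
\end{equation}

Choose a spanning tree of $G$. For $C\neq C_0$, let $p_C$ be the first edge on the path from $C$ to $C_0$ in this tree. These edges are distinct, and $\kappa_C$ embeds in $\kappa(p_C)$. So \eqref{eq:count} forces $\kappa_C=\kappa(p_C)$ and leaves no room for other edges. Thus $G$ is a tree, and each $C$ is a smooth curve of genus zero over $\kappa(p_C)$ with a rational point. This proves (1).

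For (2), set $u_C=m_C/N_C$. Since $\cW_\kappa$ has degree zero on each component $B$, we have
$$D\cdot B=(D-u_B\cW_\kappa)\cdot B=d\,(H\cdot B)+\sum_{B'\neq B}N_{B'}(u_{B'}-u_B)(B'\cdot B).$$
Fix $C\neq C_0$. Multiply this equality by $N_B$, and sum over the components $B$ whose path to $C_0$ contains $C$. None of them meets $H$, and the terms in which $B$ and $B'$ both belong to this set cancel in pairs. What remains is
$$0\leq N_CN_{C^+}(u_{C^+}-u_C)(C^+\cdot C).\qedhere$$
\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be a function field, and let $A$ be a finitely generated $k$-subalgebra of $K[x]$ that is not contained in $K$. Then $\partial(K(x),A)=\bt{K}$.
\end{thm}

The proof occupies the rest of this section. Write $F=K(x)$ and $A=k[f_1,\ldots,f_r]$. Let $d\geq1$ be the largest degree of the polynomials $f_i$, and let $n$ be the transcendence degree of $F$. If $n=1$, then $\PP^1_K$ is an adapted model whose divisor at infinity is $d\cdot\infty$, and the result is clear. We assume from now on that $n\geq2$.

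\subsection{Step 1: a map of skeleta}
Choose a model of $K$ and an adapted model of $F$ that maps to it. We apply the toroidalization theorem of Abramovich, Denef and Karu \cite[Theorem 1.1]{ADK}. It says that a dominant morphism of $k$-varieties becomes a toroidal morphism of smooth varieties with snc boundaries after projective birational modifications of the source and the target, and that the boundary of the source can be taken to contain the preimage of a given proper closed subset. We obtain a toroidal morphism
$$\pi:(W,\Delta)\to(Z,\Theta),$$
where $W$ is an adapted model of $F$, $Z$ is a model of $K$, and $\Delta$ contains both $\pi^{-1}(\Theta)$ and the support of the divisor at infinity $D$.

In formal toric coordinates, the map
\begin{equation}\label{eq:logsmooth}
\pi^*\Omega^1_Z(\log\Theta)\to\Omega^1_W(\log\Delta)
\end{equation}
is given by a constant matrix. This matrix has maximal rank because $\pi$ is generically smooth. So \eqref{eq:logsmooth} is injective with locally free cokernel.

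The generic fiber of $\pi$ is $\PP^1_K$. Let $H\subset W$ be the closure of its point $x=\infty$. Since the $f_i$ are polynomials, $H$ is the only component of $D$ that dominates $Z$. Its multiplicity in $D$ is $d$.

\begin{lemma}\label{lemm:restriction}
Restriction of valuations from $F$ to $K$ defines a map
$$\rho:\Sk(W,\Delta)\to\Sk(Z,\Theta)$$
that sends each cone linearly into a cone.
\end{lemma}
\begin{proof}
Let $w\in\sigma_S$, and let $v$ be its restriction to $K$. We first show that $v\in\Sk(Z,\Theta)$. We may assume that $v$ is non-trivial. The field $\kappa(w)$ has transcendence degree $n-1$ over $k$, and at most $1$ over $\kappa(v)$. Hence $v$ is divisorial.

Let $\eta$ generate $\Omega^{n-1}_Z(\log\Theta)$ at the center of $v$. Since \eqref{eq:logsmooth} is locally split, there is a local section $\theta$ of $\Omega^1_W(\log\Delta)$ such that $\pi^*\eta\wedge\theta$ generates $\Omega^n_W(\log\Delta)$ at the center of $w$. Write $\Omega^\bullet_v$ and $\Omega^\bullet_w$ for the differential forms on the valuation rings of $v$ and $w$ with logarithmic poles at the closed point. Pullback maps $\Omega^\bullet_v$ into $\Omega^\bullet_w$, and $\theta$ lies in $\Omega^1_w$.

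If $v$ had positive log discrepancy, then $\eta$ would lie in $\mathfrak m_v\Omega_v^{n-1}$, so that $\pi^*\eta\wedge\theta$ would lie in $\mathfrak m_w\Omega^n_w$. This is impossible, because $w$ has log discrepancy zero. By fact (b) in Section~\ref{ss:skeleta}, the valuation $v$ belongs to $\Sk(Z,\Theta)$.

The center of $v$ is the image of the generic point of $S$. So the cone $\sigma_T$ containing $v$ depends only on $S$. The coordinates of $v$ in $\sigma_T$ are the values of $w$ on local equations of the divisors $\pi^*\Theta_j$, for $j\in J(T)$. They are linear in $w$ because these divisors are supported on $\Delta$.
\end{proof}

\subsection{Step 2: integration over the fibers}
For $v\in\Sk(Z,\Theta)$, we set
$$\psi(v)=\int_{\rho^{-1}(v)\cap\{\mu\geq1\}}b\;d\chi'.$$

\begin{prop}\label{prop:fiber}
If $v$ is trivial, then $\psi(v)=\bt{K}$. Otherwise $\psi(v)=\bt{\kappa(v)(t)}$, where $t$ is an indeterminate.
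\end{prop}
\begin{proof}
Suppose that $v$ is trivial. Then $\rho^{-1}(v)$ consists of the trivial valuation and the rays attached to the components of $\Delta$ that dominate $Z$. By \eqref{eq:mu}, the locus where $\mu\geq1$ is the closed half-line $[1/d,\infty)$ in $\sigma_H$. There $b$ equals $\bt{H}=\bt{K}$, so $\psi(v)=\bt{K}$.

Now let $v$ be non-trivial. We first reduce to the case where its center is a component of $\Theta$. Suppose that $v$ has positive weights $a_i\leq a_j$ along two components of $\Theta$. Blowing up $\Theta_i\cap\Theta_j$ replaces these weights by $a_i$ and $a_j-a_i$. The weights keep a common denominator and their sum drops, so after finitely many steps only one is non-zero.

At each step, the pullback to $W$ of the ideal of the center is the sum of the ideals of two divisors supported on $\Delta$. Such an ideal becomes invertible after finitely many elementary blow-ups \cite{Go}. Thus $\pi$ lifts to the new models, and we still have $\pi^{-1}(\Theta)\cup\Supp D\subset\Delta$. The skeleta, the maps $\rho$, $b$ and $\mu$, and the integral $\psi(v)$ are unchanged. So we may assume that $v=c\cdot\mathrm{ord}_E$ for a component $E$ of $\Theta$ and some $c\in\Q_{>0}$.

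Let $\Lambda$ be the local ring of $Z$ at the generic point of $E$, with uniformizer $\varpi$ and residue field $\kappa=\kappa(v)$. Lemma~\ref{lemm:tree} applies to $\cW=W\times_Z\Spec\Lambda$, and we adopt its notation. The restriction of $D$ to $\cW$ has the form $dH+\sum m_CC$. It has non-negative degree on each $C$, being the pullback of a hyperplane.

A valuation $w\in\Sk(W,\Delta)$ restricts to $v$ if and only if its center lies on $\cW_\kappa$ and $w(\varpi)=c$. At most two components of $\Delta$ pass through any point of the surface $\cW$. It follows that $\rho^{-1}(v)$ is made up of:
\begin{itemize}
\item a point $w_C=(c/N_C)\,\mathrm{ord}_C$ for each component $C$ of $\cW_\kappa$;
\item an open segment from $w_C$ to $w_{C^+}$, centered at $p_C$, for each $C\neq C_0$;
\item an open half-line starting at $w_C$ for each point where $C$ meets a horizontal component of $\Delta$.
\end{itemize}
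By \eqref{eq:mu}, the function $\mu$ is affine on the closure of each of these pieces, and $\mu(w_C)=c\,m_C/N_C$. We group the pieces into three kinds.

First, for $C\neq C_0$, join $w_C$ to the open segment at $p_C$. On the resulting half-open segment $[w_C,w_{C^+})$, the function $b$ is constant with value $\bt{\kappa(p_C)(t)}$. This follows from Lemma~\ref{lemm:tree}(1) at the endpoint, and from fact (a) in Section~\ref{ss:skeleta} at the other points. By Lemma~\ref{lemm:tree}(2), the function $\mu$ is non-decreasing as we move towards $w_{C^+}$. So the locus where $\mu\geq1$ is empty or is again a half-open segment. Its contribution is zero.

Second, consider the open half-line at a point of a horizontal component other than $H$. This component has multiplicity zero in $D$, so $\mu$ is constant on the half-line. The function $b$ is constant there too, and the contribution is zero.

What is left is $w_{C_0}$ together with the half-line at $p_{C_0}=C_0\cap H$. On this closed half-line, $b$ is constant with value $\bt{\kappa(t)}$, and $\mu$ is strictly increasing because $d\geq 1$. The locus where $\mu\geq1$ is therefore a closed half-line, and it contributes $\bt{\kappa(t)}$.
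\end{proof}

We can now complete the proof of Theorem~\ref{thm:main}. By Lemma~\ref{lemm:restriction}, we may apply \eqref{eq:fubini} to each cone of $\Sk(W,\Delta)$. Together with Proposition~\ref{prop:integral}, this gives
$$\partial(F,A)=\int_{\Sk(Z,\Theta)}\psi\;d\chi'.$$
Proposition~\ref{prop:fiber} and fact (a) show that $\psi$ is constant on each cone $\sigma_T$. These cones have bounded Euler characteristic zero, except for the point $\sigma_Z$, where $\psi$ takes the value $\bt{K}$. Hence $\partial(F,A)=\bt{K}$.\qed

\section{Applications to Questions A and B}\label{sec:appli}

\subsection{The question of Abhyankar, Eakin and Heinzer}

\begin{thm}\label{thm:fields}
Let $K$ and $L$ be subfields of a function field $F$, both containing $k$. Suppose that $F=K(x)=L(y)$, with $x$ transcendental over $K$ and $y$ transcendental over $L$. If $K[x]\cap L[y]$ is contained neither in $K$ nor in $L$, then $K$ and $L$ are isomorphic over $k$.
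\end{thm}
\begin{proof}
Choose $f\notin K$ and $g\notin L$ in $K[x]\cap L[y]$. Applying Theorem~\ref{thm:main} twice, we get $\bt{K}=\partial(F,k[f,g])=\bt{L}$.
\end{proof}

The hypothesis on $K[x]\cap L[y]$ cannot be omitted. Let $X$ be stably rational and irrational \cite{BCSS}, and let $s\geq1$ be minimal such that $X\times\PP^s$ is rational. Then the function field $K$ of $X\times\PP^{s-1}$ is not purely transcendental, while $K(x)$ is.

\begin{cor}\label{cor:AEH}
\leavevmode
\begin{enumerate}
\item Let $R$ and $R'$ be $k$-domains whose fraction fields are finitely generated over $k$. If the $k$-algebras $R[x]$ and $R'[y]$ are isomorphic, then so are the fraction fields of $R$ and $R'$.
\item If $X$ and $Y$ are varieties such that $X\times\A^1\cong Y\times\A^1$, then $X$ and $Y$ are birational.
\end{enumerate}
\end{cor}
\begin{proof}
Let $K$ and $L$ be the two fields to be compared, and use the given isomorphism to identify $K(x)$ with $L(y)$. In both cases $x$ and $y$ lie in $K[x]\cap L[y]$, so Theorem~\ref{thm:fields} applies.
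\end{proof}

\begin{cor}\label{cor:cylinder}
If an affine variety $X$ contains a cylinder $Z\times\A^1$, then $\partial X=\bt{Z}$. In particular, the bases of any two cylinders in $X$ are birational.
\end{cor}
\begin{proof}
The algebra $\cO(X)$ is contained in $k(Z)[x]$. It is not contained in $k(Z)$, because its fraction field is $k(Z)(x)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}
When $Z$ is smooth and affine and $X$ is the whole product $Z\times\A^1$, the equality $\partial X=\bt{Z}$ can be checked by hand on a compactification $\overline Z\times\PP^1$. The strata cancel in pairs, reflecting the fact that the boundary complex of a product is a join \cite{Pa}. This gives a short proof of Corollary~\ref{cor:AEH}(2) for smooth affine varieties. It does not give Theorem~\ref{thm:fields}, Corollary~\ref{cor:cylinder} or the results below.
\end{rem}

\subsection{A criterion for strong cancellation}
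We now apply Theorem~\ref{thm:main} to the subalgebra $\cO(X)$ of the function field of $X\times\A^m$.

\begin{thm}\label{thm:strong}
Let $X$ be an affine variety of positive dimension. Assume that $\partial X$ and $\bt{X}$ have different images in $\Z[\SB]$.
\begin{enumerate}
\item For every $m\geq0$ and every cylinder $Z\times\A^1$ in $X\times\A^m$, the ring $\cO(X)$ is contained in $k(Z)$.
\item The variety $X$ has the strong cancellation property.
\end{enumerate}
If $X$ is smooth, then the assumption holds if and only if $[X]$ is not divisible by $\LL$ in $\gro(\Var_k)$.
\end{thm}
\begin{proof}
Let $W$ be a model of $k(X)$ adapted to generators of $\cO(X)$, with divisor at infinity $D$. Then $W\times\PP^m$ is an adapted model of $F=k(X\times\A^m)$, with divisor at infinity $D\times\PP^m$. Hence $\partial(F,\cO(X))$ and $\partial X$ have the same image $\stb[\Supp D]$ in $\Z[\SB]$.

Let $Z\times\A^1$ be a cylinder in $X\times\A^m$, so that $\cO(X)\subset k(Z)[x]$. If $\cO(X)$ were not contained in $k(Z)$, then Theorem~\ref{thm:main} would give $\partial(F,\cO(X))=\bt{Z}$. Since $Z$ is stably birational to $X$, this contradicts our assumption. This proves (1).

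For (2), consider an isomorphism $X\times\A^m\to Y\times\A^m$. Then $Y$ is affine, and we may identify
$$\cO(X)[x_1,\ldots,x_m]=\cO(Y)[y_1,\ldots,y_m].$$
Each coordinate $y_i$ makes $X\times\A^m$ into a cylinder with base $Y\times\A^{m-1}$. By (1), the elements of $\cO(X)$ have degree zero in every $y_i$. Thus $\cO(X)\subset\cO(Y)$. Since $X$ and $Y$ have the same dimension, each element of $\cO(Y)$ is algebraic over $k(X)$, and so has degree zero in every $x_i$. Therefore $\cO(X)=\cO(Y)$.

Finally, let $X$ be smooth, with a smooth projective compactification $\overline X$. By Example~\ref{exam:smooth}, the images of $\bt{X}$ and $\partial X$ differ by
$$\stb[\overline X]-\stb[\overline X\setminus X]=\stb[X].$$
This vanishes if and only if $\LL$ divides $[X]$.
\end{proof}

\subsection{Varieties covered by affine lines}

\begin{cor}\label{cor:complement}
Let $\overline X$ be a smooth projective variety, let $B$ be a smooth irreducible ample divisor on $\overline X$, and set $X=\overline X\setminus B$.
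\begin{enumerate}
\item If $X$ contains a cylinder, then $\overline X$ is birational to $B\times\PP^1$.
\item If $B$ is not stably birational to $\overline X$, then $X$ has the strong cancellation property.
\end{enumerate}
\end{cor}
\begin{proof}
We have $\partial X=\bt{B}$ by Example~\ref{exam:smooth}. Apply Corollary~\ref{cor:cylinder} and Theorem~\ref{thm:strong}.
\end{proof}

\begin{exam}\label{exam:hypersurface}
Let $k=\CC$ and $n\geq4$. Let $B\subset\PP^n$ be a very general hypersurface of degree $e$, where
$$\log_2(n-1)+2\leq e\leq n.$$
Schreieder proved that $B$ is not stably rational \cite{Sc}. So $X=\PP^n\setminus B$ has the strong cancellation property.

Nevertheless, an affine line in $X$ passes through every point $p$. Choose coordinates such that $p=(1:0:\cdots:0)$ and $B$ is defined by
$$z_0^e+z_0^{e-2}g_2(z_1,\ldots,z_n)+\cdots+g_e(z_1,\ldots,z_n)=0.$$
Since $e-1\leq n-1$, the forms $g_2,\ldots,g_e$ have a common zero $q\in\PP^{n-1}$. The line through $p$ and $(0:q)$ meets $B$ only at $(0:q)$.
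\end{exam}

\begin{cor}
An affine variety of positive dimension that is not stably birational to any variety of smaller dimension has the strong cancellation property.
\end{cor}
\begin{proof}
For such a variety $X$, the element $\partial X$ is a combination of classes of varieties of dimension $\dim X-1$. So the assumption of Theorem~\ref{thm:strong} holds.
\end{proof}

This covers every complex affine variety, with arbitrary singularities, that is birational to a stably irrational rationally connected threefold. Indeed, a variety of dimension at most two in the same stable birational class would be rationally connected, and hence rational.

Our last application concerns the \emph{stable equivalence problem} \cite{MRSY}. Let $V$ and $V'$ be hypersurfaces in $\A^n$, and suppose that an automorphism of $\A^{n+m}$ maps $V\times\A^m$ onto $V'\times\A^m$. Does some automorphism of $\A^n$ map $V$ onto $V'$? The answer is negative in general \cite{Po}, and positive for non-uniruled hypersurfaces \cite{Dr}.

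\begin{cor}\label{cor:stableq}
The answer is positive for every hypersurface $V\subset\A^n$, possibly singular or reducible, whose class in $\gro(\Var_k)$ is not divisible by $\LL$.
\end{cor}
\begin{proof}
The complement $X=\A^n\setminus V$ is smooth and affine, and $[X]=\LL^n-[V]$ is not divisible by $\LL$. Set $Y=\A^n\setminus V'$. The given automorphism $\Phi$ restricts to an isomorphism $X\times\A^m\to Y\times\A^m$, so $\Phi^*\cO(Y)=\cO(X)$ by Theorem~\ref{thm:strong}. Intersecting both sides with $\cO(\A^{n+m})$, we find that $\Phi^*\cO(\A^n)=\cO(\A^n)$. The induced automorphism of $\A^n$ maps $V$ onto $V'$.
\end{proof}

For instance, the affine cone over the hypersurface $B$ of Example~\ref{exam:hypersurface} is a union of lines. Its class is $1+(\LL-1)[B]$, which is not divisible by $\LL$ because $B$ is not stably rational.

\section{Several variables}\label{sec:several}

\subsection{The scope of the method}
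If $X\times\A^m\cong Y\times\A^m$ with $m\geq 1$, then Corollary~\ref{cor:AEH} shows that $X\times\PP^{m-1}$ and $Y\times\PP^{m-1}$ are birational. For $m\geq2$ we do not know whether $X$ and $Y$ must be birational. By Theorem~\ref{thm:strong}, a smooth affine counterexample would have class divisible by $\LL$. The next example shows that the direct analogue of Theorem~\ref{thm:fields} is false.

\begin{exam}
Let $k=\CC$. By \cite{BCSS}, there are non-isomorphic function fields $K$ and $L$ with a common purely transcendental extension
$$F_0=K(x_1,\ldots,x_s)=L(y_1,\ldots,y_s).$$
Let $h_1,\ldots,h_r$ generate the field $F_0$ over $k$. Choose a common denominator $P$ for the $h_i$ in $K[x_1,\ldots,x_s]$, and a common denominator $Q$ in $L[y_1,\ldots,y_s]$. Adjoin an indeterminate $u$, and set $x_{s+1}=u/P$ and $y_{s+1}=u/Q$. Then
$$F_0(u)=K(x_1,\ldots,x_{s+1})=L(y_1,\ldots,y_{s+1}).$$
The elements $u,uh_1,\ldots,uh_r$ lie in both $K[x_1,\ldots,x_{s+1}]$ and $L[y_1,\ldots,y_{s+1}]$. So the intersection of the two polynomial rings generates the whole field $F_0(u)$, although $K\not\cong L$.
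\end{exam}

\end{document}
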